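\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Id}{\mathbf{1}}

\begin{document}

\title[Sharp three-fold additive energy bound on convex curves]{A short proof of the sharp three-fold additive energy bound for points on convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cushman, Demeter and Wu proved that any $N$ points on the graph of a strictly convex function have three-fold additive energy $O_\e(N^{3+\e})$.
We give a short, self-contained proof that rests on the Cauchy--Schwarz inequality, Plancherel's theorem and the union bound.
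It uses no interlacing, no Hilbert transform, no interpolation and no iteration of exponents.
It also gives the stronger bound $O(N^3\log N)$ with an absolute constant, which is best possible.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f:\R\to\R$ is a strictly convex function and $\gamma(t):=(t,f(t))$ parametrizes its graph.
The $k$-fold additive energy of a finite subset $P$ of $\R$ or $\R^2$ is
\[
    J_k(P):=\#\{(p_1,\ldots,p_{2k})\in P^{2k}:p_1+\cdots+p_k=p_{k+1}+\cdots+p_{2k}\}.
\]
Cushman, Demeter and Wu \cite[Theorem 1.1]{CDW} showed that $J_3(\gamma(X))\leq C_\e|X|^{3+\e}$ for all finite $X\subset\R$, with $C_\e$ independent of $f$.
Our purpose is to give a simpler proof of their theorem.
The same argument replaces $|X|^\e$ by one logarithm.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for every strictly convex $f$ and every nonempty finite $X\subset\R$,
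\begin{equation}
\label{eq:main}
    J_3(\gamma(X))\leq C|X|^3(1+\log|X|).
\end{equation}
In particular, $J_3(\gamma(X))\leq C(1+\e^{-1})|X|^{3+\e}$ for every $\e>0$.
\end{theorem}

The logarithm is needed for $f(t)=t^2$ and $X=\{1,\ldots,N\}$; see \cite{Bourgain}.

\medskip

Before \cite{CDW}, incidence geometry had given the exponent $7/2$ \cite{Bombieri-Bourgain,Bourgain-Demeter,Mudgal}, and decoupling had given $3+\e$ for well-separated points \cite{Bourgain-Demeter}.
The proof in \cite{CDW} first shows that triples with equal sums interlace.
This reduces the count to solutions made of three pairs of nearby points.
These are estimated by a flat decoupling inequality for cones, which comes from the $L^p$ theory of the Hilbert transform and the Riesz--Thorin theorem.
The resulting recurrence is then iterated, with more steps as $\e\to0$.
The sequel \cite{CDW2} adapts this method to decoupling for arbitrary partitions of the parabola.

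The bound \eqref{eq:main} was proved for integer points on the parabola by Deng, Fan, Guo, Guo and Luo \cite{DFGGL}, and for rational points on the parabola and the circle by Li and Yung \cite{Li-Yung}.
Both papers run the high-low method of Guth, Maldague and Wang \cite{GMW} over a $p$-adic field, pruning wave packets at every scale.
Both also allow arbitrary weights, which we do not consider.
To our knowledge, \eqref{eq:main} is new for general convex curves.

Our proof is also of high-low type.
However, its key estimate involves one square function at one scale, and there are no wave packets to prune.
The whole proof is contained in Sections \ref{sec:prelim} and \ref{sec:proof}, and it quotes no result from the papers above.

\subsection{Applications}

The energy bounds behind the three applications in \cite{CDW} follow in a stronger form.
The deductions are in Section \ref{sec:applications}.

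\begin{corollary}
\label{cor:applications}
Let $N\geq2$.
\begin{enumerate}
    \item If $X\subset\R$ has $N$ elements and $k\geq4$, then $J_k(\gamma(X))\ll N^{2k-3}$.
    \item If $P$ consists of $N$ points on a circle, then $J_3(P)\ll N^3\log N$.
    \item If $A=\{a_1<\cdots<a_N\}\subset\R$ has strictly increasing gaps $a_{i+1}-a_i$, then $J_3(A)\ll N^4\log N$.
\end{enumerate}
\end{corollary}

For the parabola, (1) is the diameter-free estimate for the quadratic Vinogradov system, with no $\e$-loss.
When $P$ is the set of all lattice points on a circle centered at the origin, Xie and Zhang \cite{Xie-Zhang} have shown that the logarithm in (2) can be removed.
Part (3) sharpens the energy estimate used for the sumset and difference set bounds in \cite{CDW}.

\subsection{Key ideas and outline of the argument}

Consider all homomorphisms $\chi$, continuous or not, from $(\R^2,+)$ to the unit circle in $\mathbb C$.
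They form a compact group under pointwise multiplication and pointwise convergence.
Let $\PP$ be its Haar probability measure, and let $\EE$ denote expectation.
For finite $P\subset\R^2$, put
\[
    F_P=F_P(\chi):=\sum_{p\in P}\chi(p).
\]
If $P\subset\ZZ^2$, then $F_P$ is distributed like $\sum_{p\in P}e^{2\pi ix\cdot p}$ with $x$ uniform in $[0,1]^2$.
The random character lets us treat arbitrary real points in the same way.
Since $J_3(P)=\EE|F_P|^6$, it is enough to bound the tail of $F_P$.

\begin{definition}
A finite set $P\subset\R^2$ is \emph{curved} if some invertible linear map sends it into the graph of a strictly convex function.
Let $W(N)$ be the least constant such that
\[
    \PP(|F_P|>\lambda)\leq W(N)\frac{|P|^3}{\lambda^6}
\]
for all $\lambda>0$ and all curved $P$ with $|P|\leq N$.
\end{definition}

Subsets of curved sets are curved.
Also, $|F_P|\leq|P|$ gives $W(N)\leq N^3<\infty$.
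Theorem \ref{thm:main} follows by integration from the next statement.

\begin{theorem}
\label{thm:weak}
The quantity $W(N)$ is bounded by an absolute constant.
\end{theorem}

The proof has three steps.

\smallskip

\emph{Directions.}
A shear and a vertical stretch, read off from two medians of the slopes, spread out the chord directions of $P$.
This reduces the problem to the event that $F_Y$ and $F_Z$ are both large, where $Y$ runs roughly horizontally and $Z$ roughly vertically.

\smallskip

\emph{One square function.}
Let $Y\cup Z$ have $n$ points, and cut $Y$ and $Z$ into $K$ blocks each, of $O(n/K)$ consecutive points.
The square function $S$ of these blocks has mean $n$ and variance $O(n^2/K)$.
Fix a width, and call a block thin or wide according to how it compares with that width.
If $K$ is a small multiple of $\lambda^2/n$, then a sum over thin blocks can reach $\lambda$ only if $S\geq2n$.
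On the other hand, the sums over the wide blocks of $Y$ and of $Z$ both reach $\lambda$ with local probability $O(S^2/\lambda^4)$.
So all three sums are large with probability $O(n^2/(K\lambda^4))=O(n^3/\lambda^6)$.
This is Proposition \ref{prop:first}.

\smallskip

\emph{Sorting by width.}
The widths of the blocks are arbitrary, so we add the blocks to the sums in order of width, in $M$ batches.
A single batch has so few points that it rarely matters.
If none does, then at the first moment when a partial sum becomes large, both remainders are still large.
That is the situation of the previous step.
This is Proposition \ref{prop:second}.

\smallskip

Together these steps give $W(N)\leq(\frac45+CM^{-2})W(N)+CM^3$, and one fixed value of $M$ finishes the proof.

\medskip

Several ingredients are borrowed.
Blocks measured by cardinality, and their square function with the diagonal removed, appear in \cite{CDW}.
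Combining a local bilinear estimate with an $L^2$ bound for the oscillating part of a square function is the high-low method of \cite{GMW}; see \cite{FGM} for its use on superlevel sets.
Lemma \ref{lem:bilinear} is the classical argument of Fefferman and C\'ordoba \cite{Fefferman,Cordoba}.
The passage to transverse pairs is a broad--narrow argument in the sense of Bourgain and Guth \cite{Bourgain-Guth}.
Proving a loss-free weak $L^6$ bound by absorbing a small multiple of the best constant is also the scheme of \cite{DFGGL}.
What we add is the normalization by medians and the sorting by width.
These two steps remove all dependence on the curvature of $\gamma$ and on the spacing of $X$.

\bigskip

\noindent{\bf Notation.}
The relation $A\ll B$ stands for $A\leq CB$ with $C$ an absolute constant.
We use $|\cdot|$ for the cardinality of a finite set and for the area of a planar region.
We set $Q:=[-\frac12,\frac12]^2$ and $\check g(x):=\int_{\R^2}g(\xi)e^{2\pi ix\cdot\xi}\,d\xi$.

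\section{Preliminary results}
\label{sec:prelim}

\subsection{Elementary convex geometry}

Convexity enters the proof only through the two lemmas of this subsection.

\begin{lemma}
\label{lem:differences}
If $P$ is curved, then the differences $p-q$, taken over ordered pairs of distinct points of $P$, are all different.
\end{lemma}

\begin{proof}
For $h\neq0$, the function $t\mapsto f(t+h)-f(t)$ is strictly monotone.
So the vector $\gamma(t+h)-\gamma(t)$ determines both $h$ and $t$.
\end{proof}

\begin{definition}
Two disjoint subsets $Y,Z$ of a curved set form a \emph{transverse pair} if, after one invertible linear map is applied to both,
\begin{equation}
\label{eq:transverse}
    |v_2|\leq\tfrac12|v_1|\quad\text{for all }v\in Y-Y,
    \qquad
    |v_1|\leq\tfrac12|v_2|\quad\text{for all }v\in Z-Z.
\end{equation}
\end{definition}

\begin{lemma}
\label{lem:quarters}
A curved set $P$ of $n\geq2$ points can be partitioned into four possibly empty sets $P_1,\ldots,P_4$ such that $(P_1,P_3)$ and $(P_2,P_4)$ are transverse pairs and
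\begin{equation}
\label{eq:cubes}
    \sum_{i\in\{1,3\}}\sum_{j\in\{2,4\}}|P_i\cup P_j|^3\leq\frac23n^3.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $P=\gamma(X)$.
Let $s$ be the right derivative of $f$.
It is strictly increasing, and for $t<t'$ the chord from $\gamma(t)$ to $\gamma(t')$ has slope in $[s(t),s(t')]$.

Choose $b$ so that $\lfloor n/2\rfloor$ of the numbers $s(t)$, $t\in X$, are less than $b$ and the others are greater.
There is an open interval of such $b$, so we may also require that the numbers $|s(t)-b|$, $t\in X$, are distinct.
Choose $a>0$ so that $\lfloor n/2\rfloor$ of these are less than $a$ and the others are greater.
Replacing $f(t)$ by $(f(t)-bt)/a$ changes $P$ by an invertible linear map, so we may assume $b=0$ and $a=1$.

Let $P_1,\ldots,P_4$ consist of the points $\gamma(t)\in P$ with $s(t)$ in
\[
    (-\infty,-1),\qquad(-1,0),\qquad(0,1),\qquad(1,\infty),
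\]
respectively.
The chords of these sets make angles at most $\pi/8$ with the lines of inclination $-3\pi/8$, $-\pi/8$, $\pi/8$, $3\pi/8$, respectively.
The first and third lines are perpendicular, as are the second and fourth.
Since $\tan(\pi/8)<1/2$, each of the two pairs satisfies \eqref{eq:transverse} after a rotation.

The four unions in \eqref{eq:cubes} are defined by $s<0$, $s>0$, $|s|<1$ and $|s|>1$.
So the sum equals $2(\lfloor n/2\rfloor^3+\lceil n/2\rceil^3)$.
As $\lfloor n/2\rfloor\geq n/3$, this is at most $2((n/3)^3+(2n/3)^3)=\frac23n^3$.
\end{proof}

\subsection{Random characters and a bilinear inequality}

For $x\in\R^2$, put $\chi_x(v):=\chi(v)e^{2\pi ix\cdot v}$.
We need three facts about $\chi$.
\begin{enumerate}
    \item[(a)] For each $x$, the character $\chi_x$ has the same distribution as $\chi$.
    This is the translation invariance of Haar measure.
    \item[(b)] The random variables $\chi(v)$, $v\in\R^2$, are orthonormal.
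    Indeed, (a) gives $\EE\chi(v)=e^{2\pi ix\cdot v}\EE\chi(v)$ for all $x$, so $\EE\chi(v)=0$ for $v\neq0$.
    In particular, $\EE|F_P|^{2k}=J_k(P)$.
    \item[(c)] If $L$ is an invertible linear map, then $\chi\circ L$ has the same distribution as $\chi$, by the uniqueness of Haar measure.
    So applying $L$ to all our sets does not change the joint distribution of their sums.
\end{enumerate}

\begin{lemma}
\label{lem:bilinear}
Let $Y,Z$ satisfy \eqref{eq:transverse}.
If $g,h\in L^2(\R^2)$ are supported in $Y+Q$ and $Z+Q$ respectively, then
\[
    \int_{\R^2}|\check g\,\check h|^2\leq9\|g\|_2^2\|h\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $E_\xi=(Y+Q)\cap(\xi-Z-Q)$.
A difference $v$ of two points of $E_\xi$ lies both in $Y-Y+[-1,1]^2$ and in $Z-Z+[-1,1]^2$.
Hence $|v_2|\leq(|v_1|+3)/2$ and $|v_1|\leq(|v_2|+3)/2$, which forces $|v_1|,|v_2|\leq3$.
Thus $E_\xi$ has area at most $9$, and Cauchy--Schwarz gives
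\[
    |g*h(\xi)|^2=\Big|\int_{E_\xi}g(\eta)h(\xi-\eta)\,d\eta\Big|^2
    \leq9\int_{\R^2}|g(\eta)|^2|h(\xi-\eta)|^2\,d\eta.
\]
Integrate in $\xi$ and apply Plancherel's theorem.
\end{proof}

\subsection{The first key estimate}
\label{sec:blocks}

Let $(Y,Z)$ be a transverse pair satisfying \eqref{eq:transverse}, with $|Y|+|Z|\leq n$, and let $K$ be an integer with $1\leq K\leq n$.
The points of $Y$ have distinct first coordinates.
So we can cover $Y$ by $K$ disjoint closed vertical strips of finite positive width, each containing at most $\lceil n/K\rceil\leq2n/K$ points of $Y$.
Cover $Z$ by $K$ horizontal strips in the same way.

This partitions each of $Y$ and $Z$ into $K$ \emph{blocks}, some possibly empty.
The \emph{width} of a block is the width of its strip.
By \eqref{eq:transverse}, a block of width $w$ lies in an axis-parallel square of side $w$.
List all the blocks together as $I_1,\ldots,I_{2K}$, in nondecreasing order of width, and put
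\[
    T_m:=I_1\cup\cdots\cup I_m,
    \qquad
    \mu_m:=\max\big(|F_{Y\cap T_m}|,|F_{Z\cap T_m}|\big),
\]
with $T_0=\varnothing$ and $\mu_0=0$.

\begin{proposition}
\label{prop:first}
Let $1\leq m\leq2K$ and $\beta\geq\sqrt{72Kn}$.
Then the event
\[
    U_m:=\big\{\mu_m>\beta,\ \ |F_{Y\setminus T_m}|>\beta,\ \ |F_{Z\setminus T_m}|>\beta\big\}
\]
satisfies $\PP(U_m)\ll n^2/(K\beta^4)$.
\end{proposition}

\begin{proof}
By (c), we may dilate the plane so that $I_m$ has width $1$.
For $B\subset Y\cup Z$, define
\[
    g_B:=\sum_{p\in B}\chi(p)\Id_{p+Q},
    \qquad\text{so that}\qquad
    \check g_B(x)=\frac{\sin\pi x_1}{\pi x_1}\,\frac{\sin\pi x_2}{\pi x_2}\,F_B(\chi_x).
\]
Since $4/\pi^2>1/3$, we have
\begin{equation}
\label{eq:local}
    |F_B(\chi_x)|\leq3|\check g_B(x)|\qquad\text{for }x\in Q.
\end{equation}
With $n_0=|Y|+|Z|$, our square function is the random variable
\[
    S:=\sum_{j=1}^{2K}\|g_{I_j}\|_2^2
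    =n_0+\sum_{j=1}^{2K}\sum_{\substack{p,q\in I_j\\p\neq q}}|(p+Q)\cap(q+Q)|\,\chi(p-q).
\]
The coefficients in the last sum lie in $[0,1]$, and the variables $\chi(p-q)$ are orthonormal by Lemma \ref{lem:differences} and (b).
Therefore
\begin{equation}
\label{eq:variance}
    \EE(S-n_0)^2\leq\sum_j|I_j|^2\leq\frac{2n^2}{K}.
\end{equation}

Fix $\chi$, and let $V_\chi=\{x\in Q:\chi_x\in U_m\}$.
We claim that
\begin{equation}
\label{eq:claim}
    \beta^4|V_\chi|\ll(S-n_0)^2.
\end{equation}
By (a) and Fubini's theorem, $\PP(U_m)=\EE|V_\chi|$.
So \eqref{eq:variance} and \eqref{eq:claim} prove the proposition.
In proving \eqref{eq:claim}, we may assume that $V_\chi$ is nonempty.

\smallskip

\emph{The thin blocks force $S$ to be large.}
For $j\leq m$, the block $I_j$ has width at most $1$.
So $g_{I_j}$ is supported in a square of side $2$, and $\|g_{I_j}\|_1\leq2\|g_{I_j}\|_2$.
Take $x\in V_\chi$.
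Then $|F_B(\chi_x)|>\beta$ for $B=Y\cap T_m$ or for $B=Z\cap T_m$, and this $B$ is a union of at most $K$ such blocks.
By \eqref{eq:local} and Cauchy--Schwarz,
\[
    \beta<3\|g_B\|_1\leq6\sqrt{KS}.
\]
Since $\beta^2\geq72Kn$, it follows that $S\geq2n\geq2n_0$, and hence $S\leq2(S-n_0)$.

\smallskip

\emph{The wide blocks force $V_\chi$ to be small.}
The blocks of $Y\setminus T_m$ lie in disjoint closed vertical strips of width at least $1$.
If $g_{I_j}(\xi)\neq0$, then $\xi+Q$ meets the strip of $I_j$, and $\xi+Q$ can meet at most two of these strips.
Hence $\|g_{Y\setminus T_m}\|_2^2\leq2S$.
In the same way, $\|g_{Z\setminus T_m}\|_2^2\leq2S$.
By \eqref{eq:local} and Lemma \ref{lem:bilinear},
\[
    (\beta/3)^4|V_\chi|
    \leq\int_{\R^2}|\check g_{Y\setminus T_m}\,\check g_{Z\setminus T_m}|^2
    \leq36S^2\leq144(S-n_0)^2.
\]
This is \eqref{eq:claim}.
\end{proof}

\section{Proof of the main theorem}
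\label{sec:proof}

\subsection{The second key estimate}

\begin{proposition}
\label{prop:second}
Let $1\leq n\leq N$, and let $(Y,Z)$ be a transverse pair with $|Y|+|Z|\leq n$.
For every integer $M\geq1$ and every $\beta>0$,
\begin{equation}
\label{eq:second}
    \PP\big(|F_Y|>3\beta,\ |F_Z|>3\beta\big)\ll\Big(M^3+\frac{W(N)}{M^2}\Big)\frac{n^3}{\beta^6}.
\end{equation}
\end{proposition}

\begin{proof}
By (c), we may assume \eqref{eq:transverse}.
If $\beta^2<72Mn$, the right side of \eqref{eq:second} is at least $72^{-3}$.
If $\beta>n$, the event is empty.
So we may also assume $72Mn\leq\beta^2\leq n^2$.
Let $K$ be the largest multiple of $M$ with $72Kn\leq\beta^2$.
Then $\beta^2/(144n)\leq K\leq n$.

Form the blocks of Section \ref{sec:blocks}, put $r=2K/M$, and group the blocks into the batches
\[
    B_k:=T_{kr}\setminus T_{(k-1)r},\qquad1\leq k\leq M.
\]
Each batch has at most $4n/M$ points.
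By the definition of $W(N)$, the probability that one of the $2M$ sums $F_{Y\cap B_k}$, $F_{Z\cap B_k}$ exceeds $\beta$ in modulus is at most
\[
    2M\,W(N)\frac{(4n/M)^3}{\beta^6}\ll\frac{W(N)}{M^2}\,\frac{n^3}{\beta^6}.
\]

Suppose that none of them does, and that $|F_Y|,|F_Z|>3\beta$.
The sequence $\mu_0,\mu_r,\mu_{2r},\ldots,\mu_{Mr}$ then starts at $0$, ends above $3\beta$, and increases by at most $\beta$ at each step.
So $\beta<\mu_{kr}\leq2\beta$ for some $k$.
For this $k$, the triangle inequality gives $|F_{Y\setminus T_{kr}}|>\beta$ and $|F_{Z\setminus T_{kr}}|>\beta$, so $U_{kr}$ occurs.
By Proposition \ref{prop:first}, this case has probability at most
\[
    \sum_{k=1}^M\PP(U_{kr})\ll\frac{Mn^2}{K\beta^4}\ll\frac{Mn^3}{\beta^6}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:weak} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $P$ be a curved set of $n$ points, $2\leq n\leq N$, and partition it as in Lemma \ref{lem:quarters}.
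Suppose $|F_P|>\lambda$.
One possibility is that, in one of the two transverse pairs, both sums exceed $\lambda/100$ in modulus.
Otherwise we can discard from each pair a set whose sum has modulus at most $\lambda/100$.
This leaves $|F_{P_i\cup P_j}|>0.98\lambda$ for some $i\in\{1,3\}$ and $j\in\{2,4\}$.

Apply Proposition \ref{prop:second} with $\beta=\lambda/300$ to the first possibility.
Apply the definition of $W(N)$ and \eqref{eq:cubes} to the second.
Since $\frac23(0.98)^{-6}<\frac45$, we obtain, with an absolute constant $C_0\geq1$,
\[
    \PP(|F_P|>\lambda)\leq\Big(C_0M^3+\frac{C_0}{M^2}W(N)+\frac45W(N)\Big)\frac{n^3}{\lambda^6}.
\]
This inequality is trivially true for $n\leq1$ as well.
Fix an integer $M$ with $M^2\geq10C_0$.
Then
\[
    W(N)\leq C_0M^3+\frac9{10}W(N).
\]
As $W(N)$ is finite, we conclude that $W(N)\leq10C_0M^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
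Let $P=\gamma(X)$ and $N=|X|$.
We bound $\PP(|F_P|>\lambda)$ by $1$ for $\lambda\leq\sqrt N$, and by Theorem \ref{thm:weak} for larger $\lambda$.
Since $|F_P|\leq N$, fact (b) gives
\[
    J_3(P)=\int_0^N6\lambda^5\,\PP(|F_P|>\lambda)\,d\lambda
    \ll N^3+N^3\int_{\sqrt N}^N\frac{d\lambda}{\lambda}
    \leq N^3(1+\log N).
\]
The last assertion of the theorem follows from $\log N\leq N^\e/\e$.
\end{proof}

\section{Applications to higher energies, circles and convex sequences}
\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:applications}]
For (1), Theorem \ref{thm:weak} gives
\[
    J_k(\gamma(X))\ll N^3\int_0^N2k\lambda^{2k-7}\,d\lambda\leq4N^{2k-3}.
\]

For the other parts, observe that points $(t_i,y_i)$, with $t_1<t_2<\cdots<t_N$, lie on a strictly convex graph whenever the slopes of their consecutive chords strictly increase.
Indeed, for small $\eta>0$ the piecewise linear interpolant of the values $y_i-\eta t_i^2$, extended linearly, is convex, and we may add $\eta t^2$ to it.

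For (2), split $P$ between the lower and upper halves of the circle, and reflect the upper part.
Theorem \ref{thm:main} applies to each part.
Since $J_3(P)^{1/6}=\|F_P\|_{L^6(\PP)}$, the triangle inequality completes the proof.

For (3), the set $P=\{(i,a_i):1\leq i\leq N\}$ lies on a strictly convex graph.
Let $\nu(u,v)$ be the number of triples in $P^3$ with sum $(u,v)$.
Fewer than $3N$ values of $u$ occur, so Cauchy--Schwarz gives
\[
    J_3(A)=\sum_v\Big(\sum_u\nu(u,v)\Big)^2\leq3N\,J_3(P)\ll N^4\log N.\qedhere
\]
\end{proof}

\end{document}
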